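\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{set}[thm]{Setup}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem*{quest}{Main Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\om}{\omega}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\title[Complete K\"ahler-Einstein metrics on Stein spaces]{Complete K\"ahler-Einstein metrics\\ on singular Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

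\begin{abstract}
By theorems of Cheng-Yau and Mok-Yau, a relatively compact domain in a Stein manifold carries a complete K\"ahler-Einstein metric of negative curvature exactly when it is Stein. We prove the same statement in Stein spaces with log terminal singularities. The singularities need not be isolated or algebraic, they may meet the boundary, and the boundary is arbitrary. The metric is unique and satisfies Yau's Schwarz lemma. As an application, such Stein domains have plurisubharmonic exhaustions of logarithmic growth.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{The problem}
There are two basic existence theorems for K\"ahler-Einstein metrics of negative curvature. That of Aubin and Yau deals with compact manifolds with ample canonical bundle. That of Cheng-Yau and Mok-Yau \cite{CY80,MY83} deals with bounded domains of holomorphy, and characterizes them. The first was extended to varieties with log terminal singularities in \cite{EGZ09}. This paper is about the second.

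Let $X$ be an $n$-dimensional Stein space with log terminal singularities and let $\Omega\Subset X$ be a domain. A smooth metric on $K_X$ defines a volume form $\mu$ on $X_\reg$, and we set $\om=-\Ric\mu$. A \emph{K\"ahler-Einstein metric} on $\Omega$ is a K\"ahler metric $\om_\KE$ on $\Omega_\reg$ such that $\Ric\om_\KE=-\om_\KE$ and such that $\f=\log(\om_\KE^n/\mu)$ is locally bounded on $\Omega$. This does not depend on the choice of $\mu$. Equivalently, $\om_\KE=\om+dd^c\f$ with
\begin{equation}\tag{KE}\label{KE}
(\om+dd^c\f)^n=e^{\f}\mu .
\end{equation}
We call $\om_\KE$ \emph{complete} if every ball of $(\Omega_\reg,\om_\KE)$ is relatively compact in $\Omega$. This is the usual notion when $\Omega$ is smooth.

\begin{quest}
Which domains $\Omega\Subset X$ carry a complete K\"ahler-Einstein metric?
\end{quest}

\noindent{\bf Earlier results.} To our knowledge the question was open even for the trace of a small ball centered at a general non-isolated singularity. The closest results are the following.

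\smallskip\noindent
$\bullet$ \emph{Manifolds.} For smooth $X$ the answer is given by \cite{CY80,MY83}. Strongly pseudoconvex domains containing compact subvarieties are studied in \cite{vC12}.

\smallskip\noindent
$\bullet$ \emph{Dirichlet problems.} On a strongly pseudoconvex domain of a singular Stein space, the Monge-Amp\`ere equation with finite boundary values has a continuous weak solution \cite{GGZ20}. If the singularity is isolated, the solution is smooth away from it \cite{Fu21}, and it is strictly plurisubharmonic if the singularity is also smoothable \cite{GGZ23}. See \cite{DFS21} for isolated log canonical points. These regularity results use estimates along a boundary that avoids $X_\sing$, and the metrics are not complete there.

\smallskip\noindent
$\bullet$ \emph{Compact spaces.} Here singular K\"ahler-Einstein metrics are known to dominate a K\"ahler form \cite{CCH25} and to define RCD spaces \cite{GSS26}. The proofs use global approximations on a compact resolution.

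\smallskip
The classical construction has three stages, and each breaks down on a singular space. One first solves \eqref{KE} on strongly pseudoconvex subdomains, using bounded geometry. But if $X_\sing$ meets the boundary of such a subdomain, its preimage in a resolution is only weakly pseudoconvex. One then applies the Schwarz lemma, which requires some control near $X_\sing$. This control is not a local matter: the function $(1+|z_1|^2)|(z_2,\dots,z_n)|^{2-2/n}$ of \cite{Blo99} is smooth off a line and has a smooth positive Monge-Amp\`ere measure, yet it is not strictly plurisubharmonic. Finally one shows that the volume form blows up at the boundary by comparison with Euclidean geometry, which is not available at points of $\partial\Omega\cap X_\sing$.

\subsection*{Main results}
The answer turns out to be the same as in the smooth case.

\begin{bigthm}\label{thmA}
Let $X$ be a Stein space with log terminal singularities. A domain $\Omega\Subset X$ carries a complete K\"ahler-Einstein metric if and only if it is Stein. This metric is unique.
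\end{bigthm}

In particular every log terminal germ has a basis of neighborhoods with canonical K\"ahler-Einstein metrics, smooth on the regular locus. We do not discuss whether the metric completion of $\Omega_\reg$ is homeomorphic to $\Omega$. Our second result says that Yau's Schwarz lemma \cite{Yau78} holds across the singularities, with the same constant.

\begin{bigthm}\label{thmB}
Let $\om_\KE$ be the metric of Theorem~\ref{thmA}. Let $f:\Omega\to(X',\om')$ be a holomorphic map to a K\"ahler manifold whose bisectional curvature is at most $-a<0$. Then $f^*\om'\le a^{-1}\om_\KE$. In particular, $\om_\KE$ dominates on $\Omega$ a K\"ahler form defined near $\overline\Omega$.
\end{bigthm}

On a Stein domain of $\C^n$, Oka's lemma says that $-\log\delta_\Omega$ is plurisubharmonic (psh), where $\delta_\Omega$ is the boundary distance. The K\"ahler-Einstein potential provides a substitute. Below, $\delta_\Omega$ is the Euclidean distance to $X\setminus\Omega$, truncated at $1$, in an embedding of a neighborhood of $\overline\Omega$.

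\begin{bigcor}\label{corC}
Every Stein domain $\Omega\Subset X$ as above has a strictly psh exhaustion function which is smooth on $\Omega_\reg$ and bounded above by $C(1-\log\delta_\Omega)$.
\end{bigcor}

Here is an outline of the existence proof. Let $\rho$ be a smooth strictly psh exhaustion of $\Omega$.

\smallskip
\emph{Step 1.} On $\{\rho<b\}$ we solve \eqref{KE} with $\mu$ replaced by $e^{-\beta}\mu$, where $\beta$ is psh and blows up like $1/(b-\rho)$. The solution is a limit of Cheng-Yau solutions on the complement of a hypersurface. It comes with a rough estimate, which degenerates along $X_\sing$ and at the boundary.

\smallskip
\emph{Step 2.} As in \cite{GGZ23}, we apply the Chern-Lu inequality on the singular space itself to turn a rough estimate into a uniform one. This needs a new maximum principle. It rests on two facts: $X_\sing$ has codimension at least two, and the steep weight $\beta$ yields a Hardy inequality that makes boundary cut-offs harmless.

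\smallskip
\emph{Step 3.} We let $b\to\infty$. To see that the limit potential tends to $+\infty$ at the boundary, we enlarge the domain in small increments. Each increment of the potential is almost subharmonic, so its supremum is controlled by its integral. These inequalities add up, and turn $L^1$ convergence of the truncated potentials into uniform convergence.

\subsubsection*{Contents}
Section~\ref{s1} gathers barriers and integral inequalities. Steps 1 and 2 are carried out in Sections~\ref{s2} and~\ref{s3}. Section~\ref{s4} contains Step 3 and the proofs of the three statements above.

\section{Analysis on log terminal Stein spaces}\label{s1}

\subsection{Notation}
We write $dd^c=i\partial\bar\partial$ and $du\wedge d^cu=i\partial u\wedge\bar\partial u$. We replace $X$ by a connected, relatively compact Stein neighborhood of $\overline\Omega$. All the following data are then defined near the closure of $X$.

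\begin{set}\label{setup}
\begin{enumerate}
\item $X$ is embedded in $\C^N$, with coordinates $z$.
\item $mK_X$ is Cartier and generated by finitely many sections $\sigma=(\sigma_j)$. We put $\mu=(\sum_j i^{mn^2}\sigma_j\wedge\bar\sigma_j)^{1/m}$ and $\om=dd^c\log\mu$. After adding the products $z_k\sigma_j$ to the list, $\om$ is a K\"ahler form comparable to $dd^c|z|^2$.
\item $\pi:Y\to X$ is a log resolution, obtained by blowing up an ideal $(g_1,\dots,g_q)$ with zero set $X_\sing$. By Bertini's theorem we may assume that each $\{g_j\circ\pi=0\}$ is a simple normal crossing (snc) divisor. We put $E=\pi^{-1}(X_\sing)$ and
\[\psi=\log\textstyle\sum_j|g_j|^2+|z|^2,\]
and we scale the $g_j$ so that $\psi\le-1$.
\end{enumerate}
\end{set}

We identify $X_\reg$ with $Y\setminus E$. There $dd^c\psi$ coincides with a K\"ahler form $\om_Y$ of $Y$, and $e^\psi$ is smooth on $Y$. For a reduced snc divisor $B=\sum B_i$ we put $|s_B|=\prod|s_i|$, where $|s_i|\le1$ is a smooth norm of the section defining $B_i$. Since $X$ is log terminal, there is $a_0\in(0,1]$ such that
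\begin{equation}\label{basic}
\begin{gathered}
C^{-1}|s_E|^C\le e^\psi\le C|s_E|^2,\qquad C^{-1}\om\le \om_Y\le Ce^{-\psi}\om,\\
C^{-1}\om^n\le\mu\le C|s_E|^{2a_0-2}\om_Y^n .
\end{gathered}
\end{equation}
The lower bound on $\mu$ holds because each $(dz_{i_1}\wedge\dots\wedge dz_{i_n})^{\otimes m}$ is a section of $mK_X$. Unless stated otherwise, the constants $c,C>0$ depend only on Setup~\ref{setup}.

For $V\subset\Omega$ open, let $\delta_V=\min(1,\mathrm{dist}(\cdot,X\setminus V))$. Let $\cP(V)$ be the set of $u\in\mathcal C^\infty(V_\reg)$ that are locally bounded on $V$ and satisfy $\om_u:=\om+dd^cu\ge0$. By normality, such a function extends to an $\om$-psh function on $V$, and the local potentials of $\om_u$ are restrictions of psh functions on open subsets of $\C^N$ \cite{FN80,Dem85}.

When a K\"ahler metric $\om_\f$ is fixed, $\tr$ is the trace with respect to it, $\Delta=\tr dd^c$, and $|\nabla v|^2=\tr(dv\wedge d^cv)$. Integrals are over the regular locus, against $\om_\f^n$ if no measure is shown.

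\subsection{Barriers}
For $g\in\{g_1,\dots,g_q\}$, let $B$ be the reduced divisor $\{g\circ\pi=0\}$ and put
\[\psi_g=\psi+\log|g|^2\le-1,\qquad \nu=|s_B|^{-2}\om_Y^n .\]
Thus $\mu\le C\nu$ and $e^{\psi_g}\le C|s_B|^2$. The first barriers are built from conic potentials, like the subsolutions of \cite{GGZ23}.

\begin{lem}\label{barrier}
After multiplying $\sigma$ by a small constant, we have $\mu(X)\le1$ and the following.
\begin{enumerate}
\item There are $\theta>0$ and a psh function $\chi$, smooth on $X_\reg$, with $1\le\chi\le2$ and $(dd^c\chi)^n\ge e^{2-\theta\psi}\mu$.
\item For $\tau\in(0,1]$ there is a smooth psh function $\xi_\tau$ on $\{g\ne0\}$ with $\tau\psi_g\le\xi_\tau\le0$ and $(dd^c\xi_\tau)^n\ge c_\tau e^{\xi_\tau}\nu$ for some $c_\tau>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a reduced snc divisor $B'$ and $a\in(0,1]$, let $k_{B',a}=c_0\sum|s_i|^{2a}$, with $c_0$ small. Then $0\le k_{B',a}\le1$, and $\om_Y+dd^ck_{B',a}$ is a conic metric whose volume form is at least $c_a|s_{B'}|^{2a-2}\om_Y^n$. This gives (2), with $\xi_\tau=\tau(\psi_g+k_{B,\tau})$.

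For (1), take $\chi=1+e^{\theta(\psi+k_{E,\theta})}$. Then $(dd^c\chi)^n\ge c_\theta e^{n\theta\psi}|s_E|^{2\theta-2}\om_Y^n$. By \eqref{basic} this is at least $ce^{-\theta\psi}\mu$ if $\theta$ is small. Scaling $\sigma$ adjusts the constant and does not change $\om$.
\end{proof}

We keep this normalization of $\mu$ from now on.

\begin{lem}\label{small}
There is $\alpha>0$ with the following property. If $F\subset\Omega$ is compact and $\mu(F)\le\e$ with $0<\e\le1$, there is a psh function $\chi_F$, smooth on $X_\reg$, such that $-1\le\chi_F\le0$ and $(dd^c\chi_F)^n\ge c\,\e^{-n\alpha}\mu$ on $F\cap X_\reg$.
\end{lem}

\begin{proof}
Let $F'=F\cap\{e^{(n+1)\psi}\ge\e^{1/4}\}$. Off $F'$, we have $(dd^c\chi)^n\ge\e^{-\theta/(4n+4)}\mu$ on $F$. On $F'$, \eqref{basic} gives $\om^n\ge c\,\e^{1/4}\mu$.

For each coordinate projection $p_I:X\to\C^n$, the compact set $p_I(F')$ has volume at most $C\e$. Fix a ball containing all the $p_I(X)$. On its closure choose a smooth $h_I>0$ with $\|h_I\|_{L^2}\le C$ and $h_I\ge\e^{-1/2}$ on $p_I(F')$. The psh solution of $(dd^cv_I)^n=h_I\,dV$ with zero boundary values is smooth \cite{CKNS85} and bounded by a constant depending only on the ball and $\|h_I\|_{L^2}$ \cite{Kol98}. On $F'$,
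\[\Big(dd^c\sum_I v_I\circ p_I\Big)^n\ge\e^{-1/2}\sum_Ip_I^*dV\ge c\,\e^{-1/4}\mu .\]
We take for $\chi_F$ a fixed small multiple of $\chi-2+\sum v_I\circ p_I$.
\end{proof}

\begin{lem}\label{upper}
Let $V\subset\Omega$ be open and $\e\ge0$. Let $u$ be smooth on $V\setminus\{g=0\}$, with $\om_u\ge0$ and $\om_u^n\ge e^u(\mu+\e\nu)$. If $\e=0$, assume also that $u$ is locally bounded above on $V$. Then $u\le C(1-\log\delta_V)$, with $C$ independent of $V$, $u$ and $\e$.
\end{lem}

\begin{proof}
We use finitely many charts of $Y$ in which $B=\{y_1\cdots y_k=0\}$ and $\om=dd^ch$ with $h$ bounded. Fix $y\notin B$ above $V$ and let $\delta=\delta_V(\pi(y))$. Consider the polydisc centered at $y$ with radii $R_i=c\delta|y_i|$ for $i\le k$ and $R_i=c\delta$ for $i>k$. It is relatively compact in $\pi^{-1}(V)\setminus B$, and the densities of $\mu$ and $\nu$ vary on it by a bounded factor.

In the rescaled coordinates $\zeta$ of the polydisc, $p=-2\sum\log(1-|\zeta_i|^2)$ satisfies $(dd^cp)^n=C_ne^p\prod R_i^{-2}\,dV_y$. At a maximum point of $u+h-p$ we have $\om_u\le dd^cp$. It follows that
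\[e^{u}(\mu+\e\nu)\le C\delta^{-2n}\nu\quad\text{at }y .\]
So $u$ is locally bounded above in all cases, and extends to an $\om$-psh function on $\pi^{-1}(V)$. Moreover $u\le C-2n\log\delta_V-C\log|s_B|$. The mean of $-\log|s_B|$ on a ball of radius $c\delta$ is at most $C(1-\log\delta)$, so the sub-mean value inequality gives the claim.
\end{proof}

\subsection{Cutting off the singular set}
We use two standard consequences of integration by parts on a complex manifold. Let $G,\xi$ be Lipschitz with compact support. If $S$ is a smooth closed positive $(n-1,n-1)$-form and $U>0$ is smooth, Picone's inequality reads
\begin{equation}\label{picone}
\int G^2\,\frac{-dd^cU}{U}\wedge S\le\int dG\wedge d^cG\wedge S .
\end{equation}
For a K\"ahler metric and a smooth function $v$, with $v_+=\max(v,0)$,
\begin{equation}\label{cacc}
\int|\nabla(\xi v_+)|^2+\int\xi^2v_+\Delta v=\int v_+^2|\nabla\xi|^2 .
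\end{equation}

The next lemma would be false if $X_\sing$ were a divisor. The vanishing of $[E]\wedge\om_u^{n-1}$, on which it rests, is also the key point in the compact case \cite{CCH25}.

\begin{lem}\label{energy}
Let $u\in\cP(V)$ with $|u|\le M$, where $M\ge1$. For $0<t<1$,
\[\int_{\{\delta_V>t\}}\big(\psi^2\om+d\psi\wedge d^c\psi\big)\wedge\om_u^{n-1}\le C(M/t)^C .\]
\end{lem}

\begin{proof}
For $0\le k\le n-1$, let $S_k=\om_u^k\wedge\om^{n-1-k}$. This is a Bedford-Taylor product on $\pi^{-1}(V)$, and it does not charge $E$. We first check that
\begin{equation}\label{noflux}
dd^c(\psi S_k)=\om_Y\wedge S_k\quad\text{on }\pi^{-1}(V).
\end{equation}
On $Y$, the current $dd^c\psi-\om_Y$ is a combination of the components of $E$. Since $\dim\pi(E)\le n-2$, its product with the pull-back of a smooth $(n-1,n-1)$-form of $\C^N$ vanishes. Locally on $X$, the potential of $\om_u$ is a decreasing limit of smooth psh functions from $\C^N$. Now \eqref{noflux} follows from the continuity of $\psi\,dd^cv_1\wedge\dots\wedge dd^cv_{n-1}$ along locally bounded decreasing sequences of psh functions $v_j$ \cite[Ch.~III, \S4]{Dem}.

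Call a measure \emph{controlled} if its mass on $\{\delta_V>t\}$ is at most $C(M/t)^C$ for all $t$. The Chern-Levine-Nirenberg inequality \cite[Ch.~III, \S3]{Dem}, applied on balls of $Y$ of radius $ct$, shows that $|\psi|\,\om_Y\wedge S_k$ is controlled. Put
\[A_k=\psi^2\om\wedge S_k,\qquad B_k=d\psi\wedge d^c\psi\wedge S_k .\]
The measure $A_0$ has bounded mass, and we argue by induction. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $\{\delta_V>t\}$ and supported in $\{\delta_V>t/2\}$, with $d\zeta\wedge d^c\zeta$ and $\pm dd^c\zeta$ at most $Ct^{-2}\om$.

Suppose $A_k$ is controlled. Let $f$ be smooth on $(-\infty,0]$, with $f(0)=f'(0)=0$ and with $0\le f''\le1$ compactly supported. Since $f$ is affine near $-\infty$, \eqref{noflux} gives $dd^c(f(\psi)S_k)=f''(\psi)B_k+f'(\psi)\,\om_Y\wedge S_k$. Hence
\[\int\zeta f''(\psi)B_k\le\int\zeta|\psi|\,\om_Y\wedge S_k+Ct^{-2}\int_{\{\delta_V>t/2\}}A_k .\]
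Letting $f''$ increase to $1$, we see that $B_k$ is controlled.

Suppose $A_k$ and $B_k$ are controlled and $k\le n-2$. Put $\kappa_T=\min(1,(2+\psi/T)_+)$ and apply \eqref{picone} with $U=2M-u$ and $G=\zeta\kappa_T\psi$. We get
\[\frac1{3M}\int G^2\om_u\wedge S_k\le\int dG\wedge d^cG\wedge S_k+\int G^2\om\wedge S_k\le Ct^{-2}\int_{\{\delta_V>t/2\}}(A_k+B_k).\]
Letting $T\to\infty$, we see that $A_{k+1}$ is controlled.
\end{proof}

The functions $\kappa_T$ vanish near $X_\sing$ and increase to $1$ on $X_\reg$. If $\f\in\cP(V)$, $\om_\f$ is K\"ahler on $V_\reg$ and $F\subset V$ is compact, the lemma gives
\begin{equation}\label{cap}
\int_F|\nabla\kappa_T|^2\le\int_F\psi^2|\nabla\kappa_T|^2\le4\int_{F\cap\{\psi\le-T\}}|\nabla\psi|^2\xrightarrow[T\to\infty]{}0 .
\end{equation}

\subsection{A mean value inequality}
The constant in the next statement involves no curvature bound. The idea of drawing such inequalities from auxiliary Monge-Amp\`ere equations is taken from the compact theory \cite{GPSS23}.

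\begin{prop}\label{mean}
Let $\f\in\cP(V)$ with $\om_\f$ K\"ahler on $V_\reg$, and let $L\ge1$. Let $f$ be locally Lipschitz on $V_\reg$, with $|\nabla f|\le L$, and suppose that $W=\{f>0\}$ is relatively compact in $V$. Let $v$ be smooth and bounded above on $W$, and assume that
\[\Delta v\ge0\quad\text{and}\quad\mu\le\om_\f^n\le L\mu\qquad\text{on }W\cap\{v>0\}.\]
Then $\sup_{\{f>1\}}v\le C_L\int_Wv_+\,d\mu$, where $C_L$ depends only on $L$ and Setup~\ref{setup}.
\end{prop}

\begin{proof}
In this proof constants may depend on $L$. Let $G$ be Lipschitz with compact support in $V_\reg$, and zero outside $W\cap\{v>0\}$. Apply Lemma~\ref{small} to $F=\{|G|\ge\eta\}$ and $\e=\mu(\{G\neq0\})$. By the arithmetic-geometric mean inequality, $\Delta\chi_F\ge c\,\e^{-\alpha}$ on $F$. Using \eqref{picone} with $U=1-\chi_F$ and letting $\eta\to0$, we obtain the Faber-Krahn inequality
\begin{equation}\label{FK}
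\int G^2\le C\mu(\{G\ne0\})^\alpha\int|\nabla G|^2 .
\end{equation}

The rest is De Giorgi's iteration. Put $I(s,k)=\int_{\{f>s\}}(v-k)_+^2$. Let $s,h>0$ and $k'>k\ge0$. Apply \eqref{FK} and \eqref{cacc} to $G=\xi\kappa_T(v-k')_+$, where $\xi=\min(1,(f-s)_+/h)$. Letting $T\to\infty$ and using \eqref{cap}, we find
\[I(s+h,k')\le Ch^{-2}(k'-k)^{-2\alpha}I(s,k)^{1+\alpha}.\]
So the numbers $I_j=I(2s-2^{-j}s,\,k-2^{-j}k)$ satisfy $I_{j+1}\le C^{j+1}s^{-2}k^{-2\alpha}I_j^{1+\alpha}$. They tend to $0$ as soon as $k^2\ge C's^{-2/\alpha}I(s,0)$. With $M(s)=\sup_{\{f>s\}}v_+$, this means that
\[M(2s)^2\le C's^{-2/\alpha}M(s)\int_Wv_+ .\]
We iterate this inequality for $s=\frac12,\frac14,\dots$ Since $M$ is bounded, we get $M(1)\le C\int_Wv_+$.
\end{proof}

\section{Twisted K\"ahler-Einstein equations}\label{s2}

In this section and the next we work in the following situation.

\begin{set}\label{setup2}
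The domain $\Omega$ is Stein and $\rho\ge0$ is a smooth strictly psh exhaustion of $\Omega$. We fix $b$ and put
\[D=D_b=\{\rho<b\},\qquad r=b-\rho,\qquad\beta=\frac1r+\beta_0,\]
where $\beta_0\ge0$ is smooth and psh on $\Omega$. Constants denoted $C_\beta$ may depend on these data.
\end{set}

\begin{thm}\label{exist}
There is a unique $\f\in\cP(D)$ such that
\begin{equation}\label{twist}
\om_\f^n=e^{\f-\beta}\mu,\qquad\beta+1\le\f\le\beta+C_\beta\log(2+\beta).
\end{equation}
It satisfies the rough estimate
\begin{equation}\label{rough}
\log\big(1+\tr\om+|\nabla\f|^2\big)\le C_\beta\,(1/r-\psi).
\end{equation}
\end{thm}

\subsection{Comparison}
Uniqueness is contained in the following lemma.

\begin{lem}\label{comp}
Let $h\not\equiv0$ be holomorphic on $X$, with $|h|\le1$ and $h=0$ on $X_\sing$. Let $\f,u$ be smooth and $\om$-psh on $D\setminus\{h=0\}$. Assume that $\f$ satisfies \eqref{twist}, that $\om_u^n\ge e^{u-\beta}\mu$, and that $u\le\beta+C'\log(2+\beta)$ for some $C'$. Then $u\le\f$.
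\end{lem}

\begin{proof}
Let $0<s<1$ and $u_s=su+(1-s)\chi$. By concavity of $\log\det$, we have $\om_{u_s}^n\ge e^{u_s-\beta}\mu$. For $\tau>0$, the function $u_s+\tau\log|h|-\f$ tends to $-\infty$ along $\partial D$ and $\{h=0\}$. At a maximum point $\om_{u_s}\le\om_\f$, hence $u_s\le\f$ there. The maximum is therefore nonpositive. Let $\tau\to0$ and $s\to1$.
\end{proof}

\subsection{Proof of Theorem~\ref{exist}}
Fix $g\in\{g_1,\dots,g_q\}$ and a small $\e\in(0,1]$. On the Stein manifold $M=D\setminus\{g=0\}$ we first solve
\begin{equation}\label{cusp}
\om_\f^n=e^{\f-\beta}(\mu+\e\nu).
\end{equation}
The role of $\e\nu$ is to keep the solution bounded above near $\{g=0\}$.

\medskip\noindent
{\bf Step 1.} \emph{Approximate solutions.}
Let $\varrho$ be a smooth strictly psh exhaustion of $M$, let $l$ be a regular value, and put $M_l=\{\varrho<l\}$. The metric $\om_l=\om-(n+1)dd^c\log(l-\varrho)$ is complete and has bounded geometry. For $F\in\mathcal C^\infty(\overline{M_l})$, the equation $(\om_l+dd^cv)^n=e^{v+F}\om_l^n$ has a bounded smooth solution with $\om_l+dd^cv$ uniformly equivalent to $\om_l$ \cite{CY80} (see also \cite{vC12}). The volume form $(l-\varrho)^{n+1}\om_l^n$ is smooth and positive on $\overline{M_l}$. We thus get a solution $\f_l$ of \eqref{cusp} on $M_l$ with
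\begin{equation}\label{CY}
\f_l=-(n+1)\log(l-\varrho)+O(1),\qquad\tr_{\om_Y}\om_{\f_l}=O\big((l-\varrho)^{-2}\big).
\end{equation}
By the maximum principle, $\f_l$ decreases with $l$. By Lemma~\ref{barrier}, $\beta+\chi+\xi_\tau$ is a subsolution of \eqref{cusp} when $\e\le e^{-2}c_\tau$. Therefore
\begin{equation}\label{low}
\f_l\ge\beta+1+\tau\psi_g\qquad\text{if }\e\le e^{-2}c_\tau .
\end{equation}
We assume $\e\le e^{-2}c_1$, so that $\f_l\ge\psi_g$.

\medskip\noindent
{\bf Step 2.} \emph{Laplacian estimate.}
We use Tsuji's barrier \cite{Tsu88}, and treat the psh term $\beta$ as in \cite{Pau08}. Write $\f=\f_l$ and $\mathsf t=\tr_{\om_Y}\om_\f$. The Aubin-Yau inequality \cite{Siu87} reads
\[\Delta\log\mathsf t\ge-\mathsf t^{-1}\tr_{\om_Y}\Ric\om_\f-C\tr\om_Y .\]
Off $B$, both $dd^c\log\mu$ and $dd^c\log\nu$ are at least $-C\om_Y$, hence so is $dd^c\log(\mu+\e\nu)$. Thus $\Ric\om_\f\le dd^c\beta+C\om_Y$. Since $\tr_{\om_Y}\gamma\le\mathsf t\tr\gamma$ for every form $\gamma\ge0$, we get $\Delta(\log\mathsf t+\beta)\ge-C\tr\om_Y$. For a large constant $A\ge2$, the function
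\[P=\log\mathsf t+\beta+A\psi_g-2\f\]
therefore satisfies $\Delta P\ge\tr\om_Y-2n$. By \eqref{CY} it tends to $-\infty$ at $\partial M_l$. At a maximum point we have $\tr\om_Y\le2n$, so
\[\mathsf t\le C\,\om_\f^n/\om_Y^n\le Ce^{\f-\beta-\psi_g},\qquad P\le C-\f+(A-1)\psi_g\le C .\]
We have shown that, uniformly in $l$ and $\e$,
\begin{equation}\label{lap}
\tr_{\om_Y}\om_\f\le Ce^{2\f-A\psi_g}.
\end{equation}

\medskip\noindent
{\bf Step 3.} \emph{Passing to the limit.}
Local bounds on $\f$ and on its Laplacian give local bounds on all derivatives, by the complex Evans-Krylov theorem \cite{Wan12} and Schauder theory. So $\f_l$ converges smoothly on $M$ to a solution $\f^\e$ of \eqref{cusp}.

Given $x\in D$, let $V$ be the trace on $X$ of the ball of radius $r(x)^2/C_\beta$ centered at $x$. Then $V\subset D$ and $|\beta-\beta(x)|\le1$ on $V$. Lemma~\ref{upper}, applied to $\f^\e-\beta(x)-1$, gives the upper bound in \eqref{twist}, uniformly in $\e$. Hence $\f^\e$ converges smoothly on $M$ along a sequence $\e\to0$. The limit satisfies \eqref{low} for every $\tau$, so it satisfies \eqref{twist} and \eqref{lap} on $M$.

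By Lemma~\ref{comp} with $h=g_ig_j$, the solutions obtained from $g_1,\dots,g_q$ agree on overlaps. They define $\f\in\cP(D)$. As $\max_j\log|g_j|^2\ge\psi-C$, we have $\tr_{\om_Y}\om_\f\le Ce^{2\f-2A\psi}$ on $D_\reg$.

\medskip\noindent
{\bf Step 4.} \emph{The rough estimate.}
We have $\om_\f^n\ge\mu\ge ce^{n\psi}\om_Y^n$. So the eigenvalues of $\om_\f$ relative to $\om_Y$, and their inverses, are at most $\exp(C_\beta(1/r-\psi))$. On the $\om_Y$-ball of radius $re^\psi/C_\beta$ about a point of $D_\reg$, the Lipschitz functions $r$ and $e^\psi$ vary by a factor at most $2$. The interior gradient estimate for the Poisson equation on this ball bounds $|d\f|_{\om_Y}$ by an expression of the same form. This proves \eqref{rough}. \qed

\section{Uniform estimates}\label{s3}

Let $\f$ be the solution of \eqref{twist}. Note that
\begin{equation}\label{ric}
\Ric\om_\f=-\om_\f+dd^c\beta\ge-\om_\f\quad\text{on }D_\reg .
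\end{equation}

\subsection{A maximum principle}
The function $w$ below may be unbounded both near $X_\sing$ and near $\partial D$.

\begin{prop}\label{max}
Let $w:D_\reg\to[-\infty,\infty)$ be continuous, and smooth where it is finite. Assume that $w\le C'(1/r-\psi)$ for some $C'$, and that $\Delta w\ge w$ on $\{w>0\}$. Then $w\le0$.
\end{prop}

\begin{proof}
In this proof constants may depend on $\beta$ and $C'$. The function $U=\f-\beta$ satisfies $1\le U\le C\log(2+1/r)$ and
\[-\Delta U=\Delta\beta+\tr\om-n\ge2r^{-3}|\nabla r|^2-n .\]
So \eqref{picone} gives, for $G$ Lipschitz with compact support in $D_\reg$, the Hardy inequality
\begin{equation}\label{hardy}
\int G^2\,\frac{2}{rU}\,\frac{|\nabla r|^2}{r^2}\le\int|\nabla G|^2+n\int G^2 .
\end{equation}
The point is that $rU\to0$ at the boundary.

For small $s$ we have $|\f|\le C/s$ on $V=\{r>s/2\}$, and $\delta_V>cs$ on $\{r\ge s\}$. By Lemma~\ref{energy} there is $\ell_0$ such that
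\begin{equation}\label{poly}
\int_{\{r\ge s\}}\psi^2\tr\om\le Cs^{-\ell_0}.
\end{equation}
Fix $\ell$ with $2\ell>\ell_0+4$, then $s_0>0$ such that $3n\ell^2rU\le1$ on $\{r<s_0\}$. For $s<s_0/2$ put
\[\eta=\min(1,r/s_0)^\ell,\qquad\zeta_s=\min(1,(r/s-1)_+),\qquad G=\eta\,\zeta_s\,\kappa_T\,w_+ .\]
By \eqref{cacc} and the assumption on $\Delta w$,
\[\int|\nabla G|^2+\int G^2\le3\int G^2|\nabla\log\eta|^2+3\int\eta^2w_+^2|\nabla\zeta_s|^2+3\int\zeta_s^2w_+^2|\nabla\kappa_T|^2 .\]
By \eqref{hardy} and the choice of $s_0$, the first term on the right is at most half of the left-hand side. On $\{r\ge s\}$ we have $w_+\le C|\psi|/s$. So the third term tends to $0$ as $T\to\infty$, by \eqref{cap}. Finally, $\nabla\zeta_s$ is supported in $\{s\le r\le2s\}$ and $|\nabla\zeta_s|^2\le Cs^{-2}\tr\om$. By \eqref{poly}, the second term is $O(s^{2\ell-4-\ell_0})$. Letting $T\to\infty$ and then $s\to0$, we obtain $\int\eta^2w_+^2=0$.
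\end{proof}

\subsection{Schwarz lemma and gradient estimate}
Part (2) below is an estimate of Cheng-Yau type. For singular K\"ahler-Einstein potentials on compact spaces, compare \cite{Son14}.

\begin{thm}\label{unif}
\begin{enumerate}
\item If $f$ is as in Theorem~\ref{thmB}, then $f^*\om'\le a^{-1}\om_\f$ on $D_\reg$.
\item We have $\om\le C\om_\f$ and $|\nabla\f|\le C\f$, with $C$ independent of $\rho$, $b$ and $\beta_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $w=\log(a\tr f^*\om')$. By \eqref{ric}, the Chern-Lu inequality \cite{Lu68,Yau78} gives $\Delta w\ge e^w-1\ge w$ where $w$ is finite. Since $f^*\om'$ is bounded by a multiple of $\om$ on $D$, \eqref{rough} shows that Proposition~\ref{max} applies. This proves (1). Applying (1) to the inclusion of $\Omega$ in a large ball with its hyperbolic metric, we get $\om\le C\om_\f$.

For the gradient, endow $mK_X$ with the metric $(e^\f\mu)^{-m}$, whose curvature is $m\om_\f$. Then $|\sigma|^2=e^{-m\f}$. Let $\tau=\nabla^{1,0}\sigma$. The identity
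\[\Delta\log|\sigma|^2=-mn+|\tau|^2/|\sigma|^2-\big|\nabla\log|\sigma|^2\big|^2\]
and the equality $\Delta\f=n-\tr\om$ show that
\[Q:=|\tau|^2+m|\sigma|^2=me^{-m\f}H,\qquad\text{where }H=1+\tr\om+m|\nabla\f|^2 .\]
In a unitary frame, $\nabla_{\bar j}\tau_i=-m\delta_{ij}\sigma$. Hence $\partial_jQ=\langle\nabla_j\tau,\tau\rangle$, and commuting derivatives gives
\[\Delta Q=|\nabla^{1,0}\tau|^2-m(n+1)|\tau|^2+\Ric(\tau,\bar\tau).\]
As $|\nabla Q|^2\le Q\,|\nabla^{1,0}\tau|^2$, \eqref{ric} yields $\Delta\log Q\ge-m(n+1)-1$, that is,
\[\Delta\log H\ge-m-1-m\tr\om .\]
On the other hand $\f\ge1$, so
\[-\Delta\log\f=\frac{\tr\om-n}{\f}+\frac{|\nabla\f|^2}{\f^2}\ge\frac{H}{m\f^2}-n-1 .\]
Choose $A$ with $A\,dd^c|z|^2\ge m\om$, and let $w_0=\log(H/\f^2)+A|z|^2$. Then $\Delta w_0\ge ce^{w_0}-C$. For a large constant $C_1$, the function $w=w_0-C_1$ satisfies $\Delta w\ge e^w-1\ge w$ on $\{w>0\}$. By \eqref{rough} and Proposition~\ref{max} we get $w\le0$, that is, $H\le C\f^2$.
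\end{proof}

\section{Complete K\"ahler-Einstein metrics}\label{s4}

\subsection{Existence on Stein domains}
Assume that $\Omega$ is Stein, and let $\f_b\in\cP(D_b)$ be the solution of \eqref{twist} with $\beta_0=0$. We set $\f_b=+\infty$ outside $D_b$. By Lemma~\ref{comp}, $\f_b$ decreases as $b\to\infty$ to a function $\f_\KE\ge1$. By Theorem~\ref{unif} and the equation, the metrics $\om_{\f_b}$ are bounded above and below on compact subsets of $\Omega_\reg$. So the convergence is smooth there. Thus $\f_\KE\in\cP(\Omega)$ solves \eqref{KE} and satisfies the conclusions of Theorem~\ref{unif}.

\begin{thm}\label{complete}
The function $\f_\KE$ is an exhaustion of $\Omega$, and $\om_\KE=\om+dd^c\f_\KE$ is complete.
\end{thm}

\begin{proof}
The second claim follows from the first, since $|\nabla\log\f_\KE|\le C$. To prove the first, fix $K\ge1$ and put $h_K(x)=(K-x)_+$. We will show that for all large $a$,
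\begin{equation}\label{goal}
\sup_{\{\rho\ge a\}\cap\Omega_\reg}h_K(\f_\KE)\le C_K\int_\Omega\big(h_{K+2}(\f_\KE)-h_{K+2}(\f_{a-1})\big)\,d\mu,
\end{equation}
where $C_K$ depends only on $K$ and Setup~\ref{setup}. The right-hand side tends to $0$ as $a\to\infty$, by dominated convergence. So $\f_\KE\ge K-1$ outside a compact set, as required.

Fix $b>a$. For $\Lambda\gg1$ and $t\in[a,b+1]$, let $u_t\in\cP(D_b)$ be the solution of \eqref{twist} with weight
\[\beta_t=\frac1{b-\rho}+e^{\Lambda(\rho-t)} .\]
The second term acts as a wall along $\{\rho=t\}$, which we move outwards.

\medskip\noindent
{\bf Step 1.} \emph{There is $r_0>0$, independent of $t$ and $\Lambda$, such that for $\Lambda$ large}
\begin{equation}\label{wall}
u_t\ge K+1\quad\text{on }D_b\cap\{\rho\ge t-r_0\}.
\end{equation}
Since $\rho$ is strictly psh, its level sets have measure zero. So the measure of $F_t=\{|\rho-t|\le2r_0\}$ tends to $0$ with $r_0$, uniformly in $t\in[a,b+1]$. By Lemma~\ref{small} we can choose $r_0$ so that $(dd^c\chi_{F_t})^n\ge e^{4K+6}\mu$ on $F_t$. Consider the psh function
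\[u=\chi+\chi_{F_t}+(K+1)\Big(2+\frac{\rho-t}{r_0}\Big),\]
which is bounded on $D_b$. On $F_t$ we have $u\le4K+6$. Off $F_t$ we have $u-\beta_t\le2$ if $\Lambda$ is large, while $(dd^c\chi)^n\ge e^2\mu$. Hence $\om_u^n\ge e^{u-\beta_t}\mu$ everywhere. Lemma~\ref{comp} gives $u_t\ge u$, and \eqref{wall} follows because $\chi+\chi_{F_t}\ge0$.

\medskip\noindent
{\bf Step 2.} \emph{A small increment.}
Let $t<t'$ be so close that $\Lambda(t'-t)\le1$ and $\beta_t-\beta_{t'}\le1$ on $D_b$. By Lemma~\ref{comp}, the function $v=u_t-u_{t'}$ takes values in $[0,1]$. We use the metric $\om_{u_{t'}}$. By concavity of $\log\det$,
\[\Delta v\ge\log\big(\om_{u_t}^n/\om_{u_{t'}}^n\big)\ge-(\beta_t-\beta_{t'}).\]
The set $W=\{u_{t'}<K+1\}$ is relatively compact in $D_b$. On $W$ we have $\mu\le\om_{u_{t'}}^n\le e^{K+1}\mu$, hence $\Delta\chi\ge e^{-K-1}$. By \eqref{wall}, we also have on $W$
\[\beta_t-\beta_{t'}\le\e_\Lambda(t'-t),\qquad\text{where }\e_\Lambda=2\Lambda e^{-\Lambda r_0}.\]
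So $v+e^{K+1}\e_\Lambda(t'-t)\chi$ is subharmonic on $W$. By Theorem~\ref{unif}, the gradient of $f=h_{K+1}(u_{t'})$ is at most $C(K+1)$. Proposition~\ref{mean} now gives
\[\sup_{\{u_{t'}<K\}}v\le C_K\int_Wv\,d\mu+C_K\e_\Lambda(t'-t).\]
The difference $h_K(u_{t'})-h_K(u_t)$ is at most $v$, and it vanishes where $u_{t'}\ge K$. The difference $h_{K+2}(u_{t'})-h_{K+2}(u_t)$ is nonnegative, and it equals $v$ on $W$ because $v\le1$. Therefore, at every regular point of $D_b$,
\begin{equation}\label{incr}
h_K(u_{t'})-h_K(u_t)\le C_K\int_{D_b}\big(h_{K+2}(u_{t'})-h_{K+2}(u_t)\big)\,d\mu+C_K\e_\Lambda(t'-t).
\end{equation}

\medskip\noindent
{\bf Step 3.} \emph{Summation.}
Both sides of \eqref{incr} are additive in the interval $[t,t']$. Summing over a fine partition, we see that \eqref{incr} holds for $t=a$ and $t'=b+1$.

By \eqref{wall}, $h_K(u_a)=0$ on $\{\rho\ge a\}$. By Lemma~\ref{comp},
\[\f_\KE\le\f_b\le u_{b+1}\le\f_b+e^{-\Lambda}.\]
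For $\Lambda$ large we have $\beta_a\le1/(a-1-\rho)$ on $D_{a-1}$, so the same lemma gives $u_a\le\f_{a-1}$. Hence, at regular points of $\{a\le\rho<b\}$,
\[h_K(\f_b)\le C_K\int_\Omega\big(h_{K+2}(\f_\KE)-h_{K+2}(\f_{a-1})\big)\,d\mu+C_K\e_\Lambda(b+1-a)+e^{-\Lambda}.\]
Letting $\Lambda\to\infty$ and then $b\to\infty$ proves \eqref{goal}.
\end{proof}

\subsection{Uniqueness}
From now on $\Omega\Subset X$ is an arbitrary domain. The following Schwarz lemma for volume forms is proved by an integral argument of Keller-Osserman type (compare \cite{PRS05}). It needs no pointwise control of the metric near $X_\sing$.

\begin{prop}\label{vol}
Let $\om_\f$ be a complete K\"ahler-Einstein metric on $\Omega$. If $u\in\cP(\Omega)$ satisfies $u\ge0$ and $\om_u^n\ge e^u\mu$, then $u\le\f$. In particular $\f\ge\chi\ge1$.
\end{prop}

\begin{proof}
Fix $0<s<1$, and put $v=su-\f+n\log s$ and $h=e^{(1-s)u/n}\ge1$. By the arithmetic-geometric mean inequality,
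\[\Delta v\ge s\tr\om_u-n\ge n(he^{v/n}-1).\]
So $\Delta v\ge hv^2/(2n)$ on $\{v>0\}$. Choose $p\ge4$ with $(p-1)(1-s)\ge n$. On $\{v>0\}$ we have $\f<u$, hence $h^{1-p}\om_\f^n\le\mu$.

Let $\xi\ge0$ be Lipschitz with compact support in $\Omega_\reg$. Multiplying by $\xi^{2p}v_+^{p-2}$, integrating by parts and using the Cauchy-Schwarz inequality, we get
\[\int\xi^{2p}hv_+^p\le C_p\int\xi^{2p-2}v_+^{p-1}|\nabla\xi|^2 .\]
Since $v$ is locally bounded, \eqref{cap} extends this to bounded Lipschitz $\xi$ whose support is relatively compact in $\Omega$. By completeness we may take $\xi=\min(1,(2-d/R)_+)$, where $d$ is the distance to a base point. H\"older's inequality then gives
\[\int\xi^{2p}hv_+^p\le C_p^p\int_{\{v>0\}}h^{1-p}|\nabla\xi|^{2p}\le C_p'R^{-2p}\mu(\Omega).\]
Letting $R\to\infty$ we find $v\le0$. It remains to let $s\to1$.
\end{proof}

\subsection{Completeness implies the Stein property}

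\begin{prop}\label{conv}
If $\Omega$ carries a complete K\"ahler-Einstein metric $\om_\f$, then $\Omega$ is Stein.
\end{prop}

\begin{proof}
We show that $\f$ is an exhaustion. Let $d$ be the distance to a base point of $\Omega_\reg$. The numbers $\e_R=\mu(\{d\ge R\})$ tend to $0$ as $R\to\infty$. Fix $K\ge1$, and let $x\in\Omega_\reg$ with $d(x)\ge R+2$. The closure $F$ in $\Omega$ of the ball $B(x,2)$ is compact, and $\mu(F)\le\e_R$. Put
\[v=K+2-\f+\chi_F .\]
On $\{v>0\}$ we have $1\le\f\le K+2$, by Proposition~\ref{vol}. For $R$ large, Lemma~\ref{small} then gives $\Delta\chi_F\ge n\ge\Delta\f$ on $B(x,2)\cap\{v>0\}$. Proposition~\ref{mean}, with $f=2-\mathrm{dist}_{\om_\f}(x,\cdot)$, yields $v(x)\le C_K\e_R$. So $\f(x)\ge K$ if $R$ is large.

Thus the regular part of the open set $\{\f<K\}$ lies in a ball, and $\{\f<K\}\Subset\Omega$. For $A$ large, $\f+A|z|^2$ is a real-valued, upper semicontinuous, strictly psh exhaustion. A complex space with such a function is Stein \cite[Theorem~6.1]{FN80}.
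\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The two implications are Theorem~\ref{complete} and Proposition~\ref{conv}. If $\om_\f$ and $\om_{\f'}$ are complete K\"ahler-Einstein metrics, Proposition~\ref{vol} shows first that $\f,\f'\ge1$, and then that $\f\le\f'\le\f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By uniqueness, $\om_\KE$ is the limit of the metrics $\om_{\f_b}$. Theorem~\ref{unif} gives $f^*\om'\le a^{-1}\om_\KE$ and $\om\le C\om_\KE$ on $\Omega_\reg$. All local potentials are bounded and $X$ is normal, so these inequalities hold on $\Omega$ in the sense of currents.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Take $\f_\KE+A|z|^2$ with $A$ large. It is an exhaustion by Theorem~\ref{complete}, and the upper bound is Lemma~\ref{upper} with $\e=0$.
\end{proof}

\begin{thebibliography}{CKNS85}

\bibitem[B{\l}o99]{Blo99} Z.~B{\l}ocki, \emph{On the regularity of the complex Monge-Amp\`ere operator}, Contemp. Math. \textbf{222} (1999), 181--189.

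\bibitem[CKNS85]{CKNS85} L.~Caffarelli, J.~J.~Kohn, L.~Nirenberg, J.~Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. \textbf{38} (1985), 209--252.

\bibitem[CCH$^+$25]{CCH25} Y.~Chen, S.-K.~Chiu, M.~Hallgren, G.~Sz\'ekelyhidi, T.~D.~T\^o, F.~Tong, \emph{On K\"ahler-Einstein currents}, arXiv:2502.09825.

\bibitem[CY80]{CY80} S.-Y.~Cheng, S.-T.~Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem[vC12]{vC12} C.~van Coevering, \emph{K\"ahler-Einstein metrics on strictly pseudoconvex domains}, arXiv:1101.0186.

\bibitem[DFS21]{DFS21} V.~Datar, X.~Fu, J.~Song, \emph{K\"ahler-Einstein metrics near an isolated log-canonical singularity}, arXiv:2106.05486.

\bibitem[Dem85]{Dem85} J.-P.~Demailly, \emph{Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19} (1985).

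\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[EGZ09]{EGZ09} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009), 607--639.

\bibitem[FN80]{FN80} J.~E.~Forn{\ae}ss, R.~Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. \textbf{248} (1980), 47--72.

\bibitem[Fu21]{Fu21} X.~Fu, \emph{Dirichlet problem of complex Monge-Amp\`ere equation near an isolated KLT singularity}, arXiv:2106.10389.

\bibitem[GGZ20]{GGZ20} V.~Guedj, H.~Guenancia, A.~Zeriahi, \emph{Continuity of singular K\"ahler-Einstein potentials}, arXiv:2012.02018.

\bibitem[GGZ23]{GGZ23} V.~Guedj, H.~Guenancia, A.~Zeriahi, \emph{Strict positivity of K\"ahler-Einstein currents}, arXiv:2305.12422.

\bibitem[GPSS23]{GPSS23} B.~Guo, D.~H.~Phong, J.~Song, J.~Sturm, \emph{Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221.

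\bibitem[GSS26]{GSS26} B.~Guo, J.~Song, J.~Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[Ko{\l}98]{Kol98} S.~Ko{\l}odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. \textbf{180} (1998), 69--117.

\bibitem[Lu68]{Lu68} Y.-C.~Lu, \emph{Holomorphic mappings of complex manifolds}, J. Differential Geom. \textbf{2} (1968), 299--312.

\bibitem[MY83]{MY83} N.~Mok, S.-T.~Yau, \emph{Completeness of the K\"ahler-Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. \textbf{39} (1983), 41--59.

\bibitem[P\u{a}u08]{Pau08} M.~P\u{a}un, \emph{Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B \textbf{29} (2008), 623--630.

\bibitem[PRS05]{PRS05} S.~Pigola, M.~Rigoli, A.~G.~Setti, \emph{Maximum principles on Riemannian manifolds and applications}, Mem. Amer. Math. Soc. \textbf{174} (2005).

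\bibitem[Siu87]{Siu87} Y.-T.~Siu, \emph{Lectures on Hermitian-Einstein metrics for stable bundles and K\"ahler-Einstein metrics}, DMV Seminar 8, Birkh\"auser, 1987.

\bibitem[Son14]{Son14} J.~Song, \emph{Riemannian geometry of K\"ahler-Einstein currents}, arXiv:1404.0445.

\bibitem[Tsu88]{Tsu88} H.~Tsuji, \emph{Existence and degeneration of K\"ahler-Einstein metrics on minimal algebraic varieties of general type}, Math. Ann. \textbf{281} (1988), 123--133.

\bibitem[Wan12]{Wan12} Y.~Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. \textbf{19} (2012), 939--946.

\bibitem[Yau78]{Yau78} S.-T.~Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. \textbf{100} (1978), 197--203.

\end{thebibliography}

\end{document}
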